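\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ut}{U_{\mathrm{top}}}
\newcommand{\hX}{\widehat X}

\begin{document}

\title{Constructive Matrix Theory at Arbitrary Coupling:\\
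Convex Multi-Matrix Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider models of any number of Hermitian or real symmetric matrices, with a
convex and confining single trace interaction of any even order. We prove that the
partition function has no zeros, and that the free energy is analytic and bounded,
in a complex neighborhood of the interaction which is \emph{independent of the size
$N$ of the matrices}. The coupling constant can be \emph{arbitrarily large}. In the
Hermitian case it follows that the generating functions of colored maps of each
genus continue analytically across the whole convex cone, and give the $1/N$
expansion on a complex neighborhood of that cone.
\end{abstract}

\section{Introduction}

Krajewski, Rivasseau and Sazonov proved in \cite{KRS1,KRS2} that the free energy of
one $N$ by $N$ matrix with a monomial interaction of order $2p$ is analytic in a
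domain of small couplings which does not shrink as $N\to\infty$. In this paper we
obtain uniform analyticity for \emph{several matrices} and at \emph{arbitrary
coupling}, for all polynomial interactions whose trace is convex and confining.
Models with several matrices describe matter coupled to two dimensional gravity. In
general they do not reduce to integrals over eigenvalues, and no explicit change of
variables like the one of \cite{KRS2} is known for them. The problem is of Lee--Yang
type. At complex coupling the partition function is an oscillatory integral,
typically smaller than the integral of the modulus by a factor $e^{-cN^2}$, and one
has to show that it does not vanish.

For a single matrix there are results beyond small coupling. The loop vertex
expansion \cite{Riv} has a variational version for the quartic model
\cite{Saz,Riv26}, and eigenvalue methods can handle complex potentials
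\cite{BGM,GKL}. For several matrices the $1/N$ expansion is known at small real
coupling \cite{GMS,MS,PS}, and up to order $k$ for smooth real interactions whose
second derivatives are bounded by a constant of order $1/k$ \cite{JNP}. The
$N\to\infty$ limit of real uniformly convex models with bounded Hessian is studied in
\cite{Jek}. The closest result to ours is due to Guionnet and Shlyakhtenko
\cite{GS}. Using a Langevin equation with complex coefficients at $N=\infty$, they
proved analyticity of the \emph{planar} theory under an operator-valued convexity
condition, much stronger than convexity of the trace\footnote{For an action $S$ it
requires the anticommutator of $X-X'$ with $\nabla S(X)-\nabla S(X')$ to be a positive
operator. Taking $X-X'$ small and of rank one shows that this fails for
$S=\Tr(X^2/2+\lambda X^4)$, $\lambda>0$.}. We know of no earlier zero-free region
uniform in $N$ for general convex multi-matrix models at strong coupling.

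Our method replaces the sum over trees by a random deformation of the contour in the
space of Langevin paths. The deformation follows the complex Langevin equation of
Parisi and Klauder \cite{Par,Kla}, which is expected to be reliable when it stays in
a strip \cite{AGS}. We force it to stay in a strip, and compensate exactly by a
complex weight. Convexity makes the imaginary part small in normalized
Hilbert--Schmidt norm, whereas the strip must be measured in operator norm. A lemma
based on the symmetry of the model bridges this gap, and implies that the weight
grows in time at a rate $e^{-cN}$ only. At real convex couplings the dynamics
converges at rate one, and interpolation between these two rates excludes zeros.
The idea of deducing analyticity from the relaxation of a dynamics was used for spin
systems, with different tools, in \cite{Ott}.

Some hypothesis is needed at large coupling, since non-convex one-matrix models
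already have phase transitions. Let us also stress that our sectors in the coupling
constant are long but narrow. We do not recover the wide opening angle obtained in
\cite{KRS2} for one matrix at small coupling.

\section{Hermitian Case}

Fix $m\ge1$ and $p\ge2$. Let $\cH$ be the real vector space of $m$-tuples
$X=(X_1,\dots,X_m)$ of Hermitian $N$ by $N$ matrices. A tuple of complex matrices is
written $K=\Re K+\ii\Im K$ with $\Re K,\Im K\in\cH$, and
$K\cdot K'=\sum_i\Tr K_iK_i'$ is the \emph{bilinear} extension of the scalar product
of $\cH$. We identify a tuple with a block diagonal matrix. This defines its rank,
its eigenvalues, its functional calculus, its Schatten norms $\|K\|_s$ and its
operator norm $\|K\|$. We put $|K|=\|K\|_2$ and $\tr=N^{-1}\Tr$. The gradient
$\nabla$, Hessian $\nabla^2$ and Laplacian $\Delta$ of a polynomial on $\cH$ are
extended holomorphically to complex tuples.

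Let $\cP$ be the space of complex non-commutative polynomials in $m$ letters, of
degree at most $2p$ and without constant term. The norm $\|W\|_\cP$ is the sum of the
moduli of the coefficients. For $W\in\cP$ the notation $W(K)$ always means the
\emph{trace} of the polynomial evaluated at $K$. The components of $\nabla W$ are
again non-commutative polynomials. With $d\mu$ the probability measure proportional
to $e^{-N|X|^2/2}dX$, the partition function and the free energy of an interaction
$V\in\cP$ are
\begin{equation}
Z(V,N):=\int_\cH d\mu(X)\,e^{-NV(X)},\qquad F(V,N):=\frac1{N^2}\log Z(V,N).
\end{equation}

We call $U\in\cP$ \emph{admissible} if it is self-adjoint, if $X\mapsto U(X)$ is
convex on $\cH$ for every $N$, and if its homogeneous part $\Ut$ of degree $2p$ is
strictly positive on $\R^m\setminus\{0\}$, that is for $N=1$. Examples are
\[
\Tr\Big(\sum_iX_i^2\Big)^p,\qquad
\sum_i\Tr X_i^{2p}+\sum_{i<j}\sum_{k=1}^p t_{ijk}\Tr(X_i-X_j)^{2k},\quad t_{ijk}\ge0 .
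\]
Admissible interactions form a convex cone $\cC$. By Lemma \ref{interior}, $\cC$ has
non-empty interior among the self-adjoint polynomials.

Fix $U\in\cC$ and $\Lambda<\infty$. For $0<\lambda\le\Lambda$ and $W\in\cP$ define the
actions
\begin{equation}
S_0(X):=\tfrac12X\cdot X+\lambda U(X),\qquad S:=S_0+\lambda W .
\end{equation}
Thus $\nabla^2S_0\ge1$ on $\cH$. The symbols $O(1)$ and $c$ stand for positive
constants which may depend on $U$ and $\Lambda$, but not on $N$, $\lambda$, $W$ or on
the time $T$ below. Constants $C_N$ may also depend on $N$ and $\lambda$, but never on
$T$. In Lemma \ref{coercive} we show that on $\cH$
\begin{equation}\label{coer}
\Ut(X)\ge c\|X\|_{2p}^{2p},\qquad |\nabla\Ut(X)|^2\ge c\|X\|_{4p-2}^{4p-2}.
\end{equation}
By H\"older's inequality, if $\|W\|_\cP$ is below a threshold independent of $N$, then
\begin{equation}\label{stable}
\Re(U+W)(X)\ge-O(1)N\qquad(X\in\cH),
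\end{equation}
and the parts of highest degree of $\Re S$ and $\Re(\nabla S\cdot\nabla S)$ are strictly
positive on $\cH\setminus\{0\}$. We always assume that $W$ is this small.

We now introduce the representation which we shall bound. Let $\E_0$ be the
expectation for the Wiener measure on paths $X:[0,T]\to\cH$ with $X_0=0$, each
orthonormal coordinate of $X_t$ having variance $2t/N$. For an adapted, possibly
complex, drift $b$ put
\begin{equation}
\cE(b):=\exp\Big(-\frac N2\int_0^Tb_t\cdot dX_t-\frac N4\int_0^Tb_t\cdot b_t\,dt\Big).
\end{equation}
Let $B$ be a Brownian motion with the same normalization. If $b$ is real and
$dX=-b\,dt+dB$ has a unique non-exploding solution, then $\cE(b)$ is the density of its
law, by Girsanov's theorem. Given a polynomial function $f$ on $\cH$ of degree at most
$2p$, define for complex paths $K$
\begin{equation}\label{defu}
\Phi(K):=f(K_T)\exp\Big(-\frac N2S(K_T)-\int_0^T\Big[\frac N4\nabla S\cdot\nabla S
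-\frac12\Delta S\Big](K_t)\,dt\Big),
\end{equation}
and put $u_T:=\E_0\,\Phi(X)$. By the positivity just noted, $\Phi$ is bounded on every
set of paths with uniformly bounded imaginary part, locally uniformly in $W$ and $f$.
Hence $u_T$ is holomorphic in $W$ and $f$.

\begin{lemma}\label{shift}
Let $Y$ be an adapted process in $\cH$ with $Y_0=0$ and with bounded time derivative
$\dot Y$. Put $K=X+\ii Y$. Then
\begin{equation}\label{rep}
u_T=\E_0\big[f(K_T)\,\cE\big(\nabla S(K)+\ii\dot Y\big)\big].
\end{equation}
\end{lemma}

\begin{proof}
For real $s$ Girsanov's theorem gives $u_T=\E_0[\Phi(X+sY)\,\cE(s\dot Y)]$. The right
hand side is an entire function of $s$, because $Y$ and $\dot Y$ are bounded. So the
identity also holds at $s=\ii$. It\^o's formula
\[
S(K_T)=\int_0^T\nabla S(K_t)\cdot(dX_t+\ii\dot Y_t\,dt)+\frac1N\int_0^T\Delta S(K_t)\,dt
\]
turns it into \eqref{rep}.
\end{proof}

Suppose that $W$ is self-adjoint and convex. Formula \eqref{rep} with $Y=0$ then says
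that $u_T=\E f(X_T)$, where $dX=-\nabla S(X)dt+dB$ and $X_0=0$. Let $X'$ be the
stationary solution driven by the same noise. Convexity gives
$|X_T-X_T'|\le e^{-T}|X_0'|$, and $X'$ has moments of all orders. Therefore
\begin{equation}\label{realconv}
\Big|u_T-\frac{\int fe^{-NS}dX}{\int e^{-NS}dX}\Big|\le C_Ne^{-T},
\end{equation}
uniformly when such $W$, and $f$, vary in bounded sets.

We can now state the main result. The free energy is the determination of the
logarithm which is analytic in $W$ and real at $W=0$.

\begin{theorem}\label{main}
For every admissible $U$ and every $\Lambda<\infty$ there exist $\delta>0$ and a constant
$O(1)$ such that, for all $N\ge1$, all $0\le\lambda\le\Lambda$ and all complex $W\in\cP$
with $\|W\|_\cP<\delta$,
\begin{equation}
Z\big(\lambda(U+W),N\big)\neq0,\qquad \big|F\big(\lambda(U+W),N\big)\big|\le O(1).
\end{equation}
In particular $\lambda\mapsto F(\lambda U,N)$ is analytic and bounded, uniformly in $N$,
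in the sector
\begin{equation}
\{0<|\lambda|<\Lambda,\ |\arg\lambda|<\delta/\|U\|_\cP\}.
\end{equation}
\end{theorem}

The sector is obtained by choosing $W=(e^{\ii\varphi}-1)U$. Note that $U+W$ need not be
real or convex. For instance the theorem covers
$\lambda\Tr(X_1^4+X_2^4-z[X_1,X_2]^2)$ for any $\lambda>0$ and small complex $z$. By
Cauchy's inequalities it also bounds the cumulants of all orders in the model
$\lambda U$, $\lambda>0$. There is $C$ such that for all $n$ and $N$
\begin{equation}\label{cumulants}
\big|\langle W_1(X);\dots;W_n(X)\rangle^{\rm conn}\big|
\le C^n\,n!\,N^{2-n}\prod_{j=1}^n\|W_j\|_\cP .
\end{equation}

Let $\cO\subset\cP$ be the union of all the balls $\{\lambda(U+W):\|W\|_\cP<\delta\}$,
$\lambda>0$, given by the theorem. It is a connected open neighborhood of $\cC$. When two
of these balls meet, their intersection is convex and contains a self-adjoint point,
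so $F(\cdot,N)$ is single-valued on $\cO$.

\begin{corollary}\label{topo}
There are holomorphic functions $F_g$ on $\cO$ such that for every $s\ge0$
\begin{equation}\label{expansion}
F(V,N)=\sum_{g=0}^sN^{-2g}F_g(V)+O(N^{-2s-2}),
\end{equation}
uniformly on compact subsets of $\cO$. For $U\in\cC$ the function
$\lambda\mapsto F_g(\lambda U)$ is the analytic continuation, along the whole positive
axis, of the generating series of maps of genus $g$ with vertices prescribed by $U$.
\end{corollary}

In particular there is no large $N$ phase transition, of any order, within $\cC$.

\section{Proof of Theorem \ref{main}}

We have to choose $Y$ in \eqref{rep} so that the drift $\nabla S(K)+\ii\dot Y$ is almost
always real. We use a large radius $R\ge2$, fixed in Lemma \ref{moment}, and a width
$0<r\le1/2$, chosen small after $R$. We assume
\begin{equation}
\|W\|_\cP\le r^2 .
\end{equation}
The constants $O(1)$ and $c$ may depend on $R$, but not on $r$.

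Let $\chi$ be a smooth odd function with $\chi(x)=x$ on $[-R,R]$, $0\le\chi'\le1$, and
$\chi'=0$ outside $[-R-1,R+1]$. Let $\pi(y)=\operatorname{sign}(y)(|y|-r)_+$. Put
\begin{equation}
\hX:=\chi(X),\qquad D:=X-\hX,\qquad G(X,Y):=\nabla S(X+\ii Y)-\nabla S_0(X).
\end{equation}
A $1$-Lipschitz real function acts on $\cH$ as a $1$-Lipschitz map for $|\cdot|$. This
applies to $\chi$ and $\pi$. Moreover $Y\mapsto\pi(Y)$ is the gradient of a convex
function.

Write $G=\ii\nabla^2S_0(X)Y+\rho(X,Y)$. Each monomial of $\rho$ contains at least two
factors $Y$, or a coefficient of $W$. Hence there is $\kappa=\kappa(U,\Lambda,R)\ge1$ such
that, whenever $\|X\|,\|X'\|\le R+1$ and $\|Y\|,\|Y'\|\le2r$,
\begin{gather}
\|G(X,Y)\|\le\kappa r,\qquad\|\rho(X,Y)\|\le\kappa r^2,\label{G1}\\
\big|G(X,Y)-G(X',Y')-\ii\nabla^2S_0(X')(Y-Y')\big|
\le\kappa r\big(|X-X'|+|Y-Y'|\big).\label{G2}
\end{gather}
The last bound follows by telescoping each monomial. We require $\kappa r\le1/4$. Our
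deformation is defined by the system
\begin{align}
dX&=-b\,dt+dB,\qquad b:=\nabla S_0(X)+\Re G(\hX,Y),\label{eqX}\\
\dot Y&=-\Im G(\hX,Y)-2\kappa\,\pi(Y),\label{eqY}
\end{align}
with $X_0=Y_0=0$. As long as $\|X\|\le R$ and $\|Y\|\le r$ it is the complex Langevin
equation $dK=-\nabla S(K)dt+dB$.

We say that a functional $h(B)$ with values in a normed space is \emph{$L$-Lipschitz}
if the distance between $h(B+\beta)$ and $h(B)$ is at most
$L(\int_0^T|\dot\beta_t|^2dt)^{1/2}$, for every absolutely continuous $\beta$ with
$\beta_0=0$. For matrix values we use the norm $|\cdot|$.

\begin{lemma}\label{flow}
For every continuous path $X$, equation \eqref{eqY} has a unique global solution. It is
adapted, has bounded derivative, and satisfies
\begin{equation}\label{Ybounds}
\|Y_t\|<2r,\qquad|Y_t|\le\kappa r^2\sqrt{mN}.
\end{equation}
For every continuous $B$ the system \eqref{eqX}--\eqref{eqY} has a unique global
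solution. The functional $X_t$ is $1$-Lipschitz and $Y_t$ is $\kappa r$-Lipschitz. As
elements of $L^2([0,T],\cH)$, the paths $X$ and $Y$ are $2$-Lipschitz and
$2\kappa r$-Lipschitz.
\end{lemma}

\begin{proof}
The equations for $X-B$ and $Y$ are locally Lipschitz ordinary differential equations.
Suppose that $\|Y\|$ first reaches $2r$ at time $t$, say with $Y_te=2re$ for a unit
vector $e$. By \eqref{G1}, $\langle e,\dot Y_te\rangle\le\kappa r-2\kappa r<0$, which is
impossible at a first hitting time. The eigenvalue $-2r$ is excluded in the same way.
Since $\nabla^2S_0\ge1$ and $Y\cdot\pi(Y)\ge0$, we have
$\frac d{dt}|Y|\le-|Y|+\kappa r^2\sqrt{mN}$. This proves \eqref{Ybounds}. Convexity gives
$\frac d{dt}|X-B|\le|\nabla S_0(B)|+\sqrt{mN}$, so $X$ does not explode.

Let $(X',Y')$ be the solution driven by $B+\beta$, and put $x=|X-X'|$, $y=|Y-Y'|$. The
Hessian term in \eqref{G2} is purely imaginary, so it only enters the equation for $Y$,
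where it is contracting. Using also the monotonicity of $\nabla S_0$ and $\pi$ we get,
almost everywhere,
\[
\dot x\le-x+\kappa r(x+y)+|\dot\beta|,\qquad\dot y\le-y+\kappa r(x+y).
\]
Hence $x_t+y_t\le\int_0^te^{-(t-s)/2}|\dot\beta_s|ds$ and
$y_t\le\kappa r\int_0^te^{-(t-s)}(x_s+y_s)ds$. The Cauchy--Schwarz and Young inequalities
give the four Lipschitz constants.
\end{proof}

By \eqref{Ybounds} the root mean square of the eigenvalues of $Y_t$ is $O(1)r^2$, far
below the threshold $r$ at which $\pi$ starts to act. We need this threshold to be
avoided by \emph{all} eigenvalues. Call a matrix-valued functional \emph{equivariant}
if $h(\sigma B\sigma^{-1})=\sigma h(B)\sigma^{-1}$ for every signed permutation matrix
$\sigma$. The components of $X_t$ and $Y_t$ are equivariant. The next lemma is proved in
Section \ref{secnorm}.

\begin{lemma}\label{norm}
For every $L$ there exist $\eta(L)>0$ and $N(L)$, independent of $T$, with the following
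property. If $N\ge N(L)$ and $h$ is an equivariant $L$-Lipschitz functional with values
in Hermitian $N$ by $N$ matrices, then
\[
N^{-1}\E\|h\|_1\le\eta(L)\quad\Longrightarrow\quad\PP(\|h\|>1)\le N^{-1/2}.
\]
\end{lemma}

Let $\xi(X)$ be the distance, for $|\cdot|$, from $X$ to the ball $\{\|X\|\le R-1\}$.
Then $|D|\le\xi$. The excursions out of the good region are measured by
\begin{equation}
A:=\Big(\xi(X_T)^2+\int_0^T\big[\xi(X_t)^2+r^{-2}|\pi(Y_t)|^2\big]dt\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{moment}
One can choose $R$, $\gamma>0$ and $N_0$, depending only on $U$ and $\Lambda$, so that for
all small enough $r$, all $N\ge N_0$ and all $T$,
\begin{equation}
\E\,e^{\gamma NA^2}\le2\exp\big((T+1)e^{-cN}\big).
\end{equation}
\end{lemma}

\begin{proof}
It\^o's formula, $\nabla^2S_0\ge1$ and $\|G(\hX,Y)\|\le1$ give
\[
\frac d{dt}\E|X_t|^2\le-\E|X_t|^2+\big(|\nabla S_0(0)|+\sqrt{mN}\big)^2+2mN .
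\]
So $\E|X_t|^2\le C_0N$ with $C_0$ \emph{independent of $R$}. We fix
$R_0=\max(1,\sqrt{C_0}/\eta(1))$ and $R=R_0+2$. This determines $\kappa$. Lemma \ref{norm}
applies with $L=1$ to the components of $X_t/R_0$. By Lemma \ref{flow} it applies with
$L=2\kappa$ to those of $2Y_t/r$, provided $2\kappa r\sqrt m\le\eta(2\kappa)$. For large $N$
the medians of $\|X_t\|$ and $\|Y_t\|/r$ are therefore at most $R_0$ and $1/2$.

By Gaussian concentration \cite{Led}, a real $L$-Lipschitz functional exceeds its
median, or its mean, by more than $s$ with probability at most $e^{-Ns^2/4L^2}$. Thus
for all $t$ and $s\ge0$
\begin{equation}\label{tails}
\PP(\|X_t\|>R_0+s)\le e^{-Ns^2/4},\qquad
\PP\big(\|Y_t\|/r>\tfrac12+s\big)\le e^{-Ns^2/4\kappa^2}.
\end{equation}
We have $\xi(X)^2\le mN(\|X\|-R_0-1)_+^2$ and $|\pi(Y)|^2\le mN(\|Y\|-r)_+^2$. It follows
that $2N\,\E A^2\le(T+1)e^{-cN}$ for large $N$. By Lemma \ref{flow}, $A$ is
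$(5+4\kappa^2)^{1/2}$-Lipschitz. Hence $\E e^{2\gamma N(A-\E A)^2}\le2$ for some
$\gamma=\gamma(\kappa)\le1$. We conclude with $A^2\le2(A-\E A)^2+2\E A^2$.
\end{proof}

This controls the large eigenvalues of $X$ quadratically. Higher powers are handled by
the smooth function
\[
\Psi(X):=S_0(X)-S_0(\hX)
\]
and by the following deterministic bounds, proved in Section \ref{seclarge}.

\begin{lemma}\label{large}
For all $X,H\in\cH$ with $\|H\|\le1$,
\begin{gather}
\Psi\ge-O(1)\xi^2,\label{L1}\\
\lambda^2\|D\|_{4p-2}^{4p-2}\le O(1)\big(|\nabla\Psi|^2+\xi^2\big),\label{L2}\\
N^{-1}\Delta\Psi-(\nabla S_0(X)+H)\cdot\nabla\Psi
\le-\tfrac14|\nabla\Psi|^2+O(1)\xi^2.\label{L3}
\end{gather}
\end{lemma}

\begin{lemma}\label{growth}
There is $r>0$ such that for $N\ge N_0$, $0<\lambda\le\Lambda$ and $\|W\|_\cP\le r^2$,
\begin{equation}\label{grow}
|u_T|\le C_N\exp\big(Te^{-cN}\big),
\end{equation}
uniformly in $W$, and in $f$ in a bounded set.
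\end{lemma}

\begin{proof}
Insert the solution of \eqref{eqY} in Lemma \ref{shift}. The drift is
\[
\nabla S(K)+\ii\dot Y=b+v,\qquad v:=G(X,Y)-G(\hX,Y)-2\ii\kappa\,\pi(Y).
\]
The factor $\cE(b)$ changes the Wiener measure into the law of \eqref{eqX}. Therefore
\[
u_T=\E[f(K_T)\cM],\qquad
\cM:=\frac{\cE(b+v)}{\cE(b)}
=\exp\Big(-\frac N2\int_0^Tv\cdot dB-\frac N4\int_0^Tv\cdot v\,dt\Big).
\]
By \eqref{Ybounds} and \eqref{tails}, $\E|f(K_T)|^2\le C_N$. We have
$|\cM|^2\le\exp(-N\int\Re v\cdot dB+\frac N2\int|v|^2dt)$, and the supermartingale
$\exp(-2N\int\Re v\cdot dB-4N\int|\Re v|^2dt)$ has expectation at most one. Two uses of
the Cauchy--Schwarz inequality give
\begin{equation}\label{uv}
|u_T|\le C_N\Big(\E\,e^{5N\int_0^T|v|^2dt}\Big)^{1/4}.
\end{equation}

Substitute $X=\hX+D$ in $G(X,Y)-G(\hX,Y)$. Every monomial which survives has a factor
$\lambda$, has a factor $Y$ or a coefficient of $W$, and has $j$ factors $D$ with
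$1\le j\le2p-1$. By H\"older's inequality its norm $|\cdot|$ is at most
$O(1)\lambda r\|D\|_{2j}^j$. Since $\|D\|_{2j}^{2j}\le|D|^2+\|D\|_{4p-2}^{4p-2}$, the bound
\eqref{L2} yields a constant $C_1=O(1)$ such that
\[
10\int_0^T|v|^2dt\le C_1r^2(I+A^2),\qquad I:=\int_0^T|\nabla\Psi(X_t)|^2dt .
\]
Put $\cN=\int_0^T\nabla\Psi(X_t)\cdot dB_t$. It\^o's formula for $\Psi(X_T)$, together with
\eqref{L1} and \eqref{L3}, gives $I/4\le\cN+O(1)A^2$. Take $\theta=8C_1r^2$, with $r$ so
small that $\theta\le1/8$. Then $\theta I/8\le\theta\cN-\theta^2I+O(1)\theta A^2$, so that
\[
10N\int_0^T|v|^2dt\le N(\theta\cN-\theta^2I)+O(1)r^2NA^2 .
\]
The quadratic variation of $\cN$ is $2I/N$, hence $\E e^{N(\theta\cN-\theta^2I)}\le1$. We
finally choose $r$ so that the coefficient $O(1)r^2$ is at most $\gamma$. Then the
expectation in \eqref{uv} is at most $(\E e^{\gamma NA^2})^{1/2}$, and Lemma \ref{moment}
gives \eqref{grow}.
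\end{proof}

To finish we place a given complex $W$ in a holomorphic family whose real members are
convex. Lemma \ref{interior} provides a self-adjoint $U_*\in\cP$ such that $U_*+V$ is
convex, for all $N$, whenever $V$ is self-adjoint and $\|V\|_\cP\le1$. Write
$W=W'+\ii W''$ with $W'$, $W''$ self-adjoint, and set
\begin{equation}
W_\zeta:=W'+\zeta W''+2\|W\|_\cP\,(1+\zeta^2)\,U_* .
\end{equation}
Then $W_\zeta$ is convex for real $\zeta$, and $W_\zeta=W$ at $\zeta=\ii$. If $\delta$ is
small and $\|W\|_\cP<\delta$, we have $\|W_\zeta\|_\cP<r^2$ for $|\zeta|\le2$. Let
$u_T(\zeta)$ correspond to the perturbation $W_\zeta$ and to the observable
$f=N\lambda\,\partial_\zeta W_\zeta$. Let $z(\zeta)=Z(\lambda(U+W_\zeta),N)$.

Fix $N$. For integer $n$ the holomorphic function $u_{n+1}-u_n$ is bounded by
$C_Ne^{-n}$ on $[-2,2]$, by \eqref{realconv}. It is bounded by $C_N\exp(ne^{-cN})$ on the
disk $|\zeta|\le2$, by \eqref{grow}. In each half disk, the harmonic measure of the
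diameter seen from a point with $|\zeta|\le3/2$ is at least an absolute constant
$\omega>0$. The two-constants theorem gives
\[
|u_{n+1}(\zeta)-u_n(\zeta)|\le C_N\exp\big(-n(\omega-e^{-cN})\big),\qquad|\zeta|\le3/2 .
\]
Enlarge $N_0$ so that $e^{-cN_0}<\omega$. For $N\ge N_0$ the sequence $u_n$ then converges
uniformly on $|\zeta|<3/2$ to a holomorphic function $u$, however large $C_N$ may be. By
\eqref{realconv} we have $z'=-uz$ for real $\zeta$, hence on the whole disk. Since
$z(0)>0$,
\[
Z(\lambda(U+W),N)=z(\ii)=z(0)\exp\Big(-\int_0^{\ii}u(\zeta)\,d\zeta\Big)\neq0 .
\]

For each of the finitely many $N<N_0$, the partition function is jointly continuous in
$\lambda\in[0,\Lambda]$ and $W$ by \eqref{stable}, and positive at $W=0$. Reducing $\delta$
takes care of these $N$. Finally \eqref{stable} gives $\Re F\le O(1)$, and Jensen's
inequality gives $F(\lambda U,N)\ge-\lambda N^{-1}\int U\,d\mu\ge-O(1)$. The
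Borel--Carath\'eodory inequality on the complex lines through $W=0$ bounds $|F|$ by
$O(1)$ for $\|W\|_\cP<\delta/2$. Renaming $\delta$ proves Theorem \ref{main}.\qed

\section{From the trace norm to the operator norm}\label{secnorm}

Here we prove Lemma \ref{norm}. It can be seen as a finite $N$ substitute for the
ultracontractivity of the free Ornstein--Uhlenbeck semigroup \cite{Bia}. We use the
multiplicity argument of Sarnak and Xue \cite{SX}. We also use the observation of
Haagerup and Thorbj{\o}rnsen \cite{HT} that errors of order $N^{-2}$ in normalized traces
are too small to hide one eigenvalue.

Condition $h$ on the increments of $B$ over a dyadic partition of $[0,T]$. This
preserves equivariance and the Lipschitz constant, and does not increase $\E\|h\|_1$.
As the partition is refined, the conditional expectations converge to $h$ in $L^1$. We
may therefore assume that $h$ is a function of a standard Gaussian vector $g\in\R^n$,
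made of the orthonormal coordinates of finitely many Hermitian matrices, and that
\begin{equation}\label{lip}
|h(g)-h(g')|\le\ell N^{-1/2}|g-g'|,\qquad\ell:=\sqrt2\,L .
\end{equation}
No constant below depends on $n$. For matrix-valued $q(g)$ we write
$\|q\|_{L^s}^s=N^{-1}\E\|q\|_s^s$. The symbol $C_d$ denotes constants which depend only
on the integer $d\ge1$.

\begin{lemma}\label{nash}
Let $N>2d+1$. Every equivariant polynomial $q$ of degree at most $d$ satisfies
$\|q\|_{L^4}\le C_d\|q\|_{L^2}$. Every equivariant Hermitian Lipschitz function $q$
satisfies
\begin{equation}\label{poinc}
\|q\|_{L^2}^2\le\frac2d\sum_{\alpha=1}^n\|\partial_\alpha q\|_{L^2}^2+C_d\|q\|_{L^1}^2 .
\end{equation}
\end{lemma}

\begin{proof}
The projections on the Wiener chaoses preserve equivariance. For the first claim we may
thus take a Wick-ordered homogeneous polynomial
\[
q=\sum_{\alpha_1,\dots,\alpha_k}\mathsf A_{\alpha_1\dots\alpha_k}
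:\!g_{\alpha_1}\cdots g_{\alpha_k}\!:\,,\qquad k\le d,
\]
where the matrix-valued tensor $\mathsf A$ is symmetric and invariant. With
$|\mathsf A|$ its Hilbert--Schmidt norm, $\|q\|_{L^2}^2=k!\,|\mathsf A|^2/N$. For
$0\le j\le k$ view $\mathsf A$ as an operator
\[
\mathsf A_j:\C^N\otimes(\C^n)^{\otimes(k-j)}\longrightarrow\C^N\otimes(\C^n)^{\otimes j}.
\]
It intertwines the actions of the signed permutations, so the eigenspaces of
$\mathsf A_j^*\mathsf A_j$ are invariant.

A diagonal sign matrix $(\epsilon_a)$ multiplies the basis vector $e_a$ by $\epsilon_a$, and
the matrix unit $e_be_c^*$ by $\epsilon_b\epsilon_c$. The characters which occur in the
domain of $\mathsf A_j$ are therefore of the form $\prod_{a\in E}\epsilon_a$, where the
cardinality of $E$ is odd and at most $2d+1<N$. A non-zero invariant subspace contains
one such character together with all its images under permutations, and there are at
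least $N$ of them. Hence every eigenvalue of $\mathsf A_j^*\mathsf A_j$ has multiplicity
at least $N$. This gives
\[
\|\mathsf A_j\|^2\le|\mathsf A|^2/N,\qquad
|\mathsf A_j^*\mathsf A_j|^2\le|\mathsf A|^4/N .
\]
By Wick's product formula \cite[Proposition 1.1.3]{Nua}, $q^*q$ is the sum over $j$ of
the Wick polynomials of degree $2k-2j$ with coefficient tensors
$j!\binom kj^2\mathsf A_j^*\mathsf A_j$. Therefore
$\|q\|_{L^4}^2=\|q^*q\|_{L^2}\le C_d|\mathsf A|^2/N$, which is the first claim.

For the second, write $q=q_{\le d}+q_{>d}$ according to the chaos decomposition. We have
$d\,\|q_{>d}\|_{L^2}^2\le\sum_\alpha\|\partial_\alpha q\|_{L^2}^2$. By the first claim and
H\"older's inequality,
\[
\|q_{\le d}\|_{L^2}^2=\E\tr(q\,q_{\le d})\le C_d\|q\|_{L^{4/3}}\|q_{\le d}\|_{L^2},
\qquad\|q\|_{L^{4/3}}^2\le\|q\|_{L^1}\|q\|_{L^2}.
\]
Thus $\|q_{\le d}\|_{L^2}^2\le\frac12\|q\|_{L^2}^2+C_d\|q\|_{L^1}^2$, and \eqref{poinc}
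follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{norm}]
Apply to $h$ the $1$-Lipschitz function $x\mapsto\min(|x|,1)$. We may then assume
$0\le h\le1$, and we have to bound $\PP(\|h\|=1)$. The moments $M_j=\E\tr h^j$ are
non-increasing in $j$.

We use \eqref{poinc} with $q=h^k$. In an eigenbasis of $h$, with eigenvalues $x_a$,
\[
(\partial_\alpha q)_{ab}=\Big(\sum_{j=0}^{k-1}x_a^jx_b^{k-1-j}\Big)(\partial_\alpha h)_{ab},
\qquad\sum_\alpha|(\partial_\alpha h)_{ab}|^2\le\frac{\ell^2}N .
\]
The inequality holds because the adjoint of the differential of $h$ has norm at most
$\ell N^{-1/2}$, by \eqref{lip}. Consequently
\[
\sum_\alpha\tr(\partial_\alpha q)^2\le\ell^2\sum_{i+j=2k-2}(1+\min(i,j))\tr h^i\,\tr h^j .
\]
The weights in this sum add up to $k^2$. As a function of $g$, $\tr h^j$ has Lipschitz
constant at most $j\ell/N$. By the Gaussian Poincar\'e inequality the covariance of
$\tr h^i$ and $\tr h^j$ is at most $ij\ell^2N^{-2}\le k^2\ell^2N^{-2}$. We obtain
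\begin{equation}\label{recursion}
M_{2k+1}\le M_{2k}\le\frac{4\ell^2}d\sum_{i=0}^{k-1}(i+1)M_iM_{2k-2-i}
+C_dM_k^2+\frac{2\ell^4k^4}{N^2}.
\end{equation}

Choose $d$ with $512\,\ell^2/d\le1/200$, then $\theta\in(0,1]$ with $C_d\theta\le1/200$, and
put $\eta(L)=\theta/216$. We claim that for large $N$
\begin{equation}\label{induction}
M_j\le\theta\,2^{-j}j^{-3}\qquad\text{for }1\le j\le J:=\lceil\tfrac32\log_2N\rceil .
\end{equation}
For $j\le3$ this follows from $M_j\le M_1\le\eta(L)$. Assume it for $j<2k$, where $k\ge2$
and $2k\le J$. For $i\le k-1$ we have $M_{2k-2-i}\le32\,\theta\,4^{-k}k^{-3}2^i$, and
\[
\sum_{i=0}^{k-1}(i+1)2^iM_i\le1+\sum_{i\ge1}\frac{i+1}{i^3}\le4 .
\]
So each of the first two terms on the right of \eqref{recursion} is at most
$\theta4^{-k}k^{-3}/200$. The same is true of the third when $N\ge N(L)$, since
$4^{-k}\ge N^{-3/2}/2$ and $k=O(\log N)$. The total is less than
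$\theta4^{-k}k^{-3}/54\le\theta2^{-2k-1}(2k+1)^{-3}$. This proves \eqref{induction} for $2k$
and $2k+1$. Finally $\PP(\|h\|=1)\le NM_J\le N^{-1/2}$.
\end{proof}

\section{The large eigenvalues}\label{seclarge}

Here we prove Lemma \ref{large}. Call an eigenvalue of $X$ \emph{large} if it lies
outside $[-R,R]$, and let $k$ be the number of large eigenvalues. Then
\[
\operatorname{rank}D\le k\le\xi^2,\qquad|D|\le\xi .
\]
The point is that all error terms are proportional to $k$ or to $\xi^2$, and not to $N$.
We put $\Theta=\lambda^2\|D\|_{4p-2}^{4p-2}$.

By convexity $\Psi\ge\nabla S_0(\hX)\cdot D\ge-O(1)\|D\|_1\ge-O(1)\sqrt k\,|D|$. This is
\eqref{L1}.

Let $\mathsf J$ be the differential of $X\mapsto\hX$. In an eigenbasis of $X_i$ it
multiplies the entry $(a,b)$ of the $i$-th component by the divided difference
$\chi[x_a,x_b]\in[0,1]$ (see \cite{Bha} for this formula and its second order version).
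This factor equals $1$ unless $x_a$ or $x_b$ is large. We have
\[
\nabla\Psi=\Gamma+\Gamma',\qquad\Gamma:=\nabla S_0(X)-\nabla S_0(\hX),\qquad
\Gamma':=(1-\mathsf J)\nabla S_0(\hX).
\]
The matrix $\Gamma'$ is supported on $k$ rows and $k$ columns. Its entries are bounded in
modulus by those of $\nabla S_0(\hX)$, whose operator norm is $O(1)$. Every monomial of
$\Gamma$, written in terms of $\hX$ and $D$, contains a factor $D$. Hence
\begin{equation}\label{ranks}
|\Gamma'|^2\le O(1)k,\qquad\operatorname{rank}\nabla\Psi\le O(1)k .
\end{equation}

Next, $\Gamma=D+\lambda[\nabla U(X)-\nabla U(\hX)]$, and the scalar product of these two
terms is non-negative because $U$ is convex. The bracket equals $\nabla\Ut(D)$ plus
monomials with $j$ factors $D$, $1\le j\le2p-2$. For any $\epsilon>0$ the squared norm of
such a monomial is at most
$O(1)\|D\|_{2j}^{2j}\le\epsilon\|D\|_{4p-2}^{4p-2}+C_\epsilon|D|^2$. With \eqref{coer} we get
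$|\Gamma|^2\ge c\,\Theta-O(1)\xi^2$. Together with \eqref{ranks} this proves \eqref{L2}.

For the drift term in \eqref{L3} write
$\nabla S_0(X)+H=\nabla\Psi-\Gamma'+[\nabla S_0(\hX)+H]$. The bracket has operator norm
$O(1)$, and $\|\nabla\Psi\|_1\le O(1)\sqrt k\,|\nabla\Psi|$ by \eqref{ranks}. Therefore
\begin{equation}\label{driftbound}
(\nabla S_0(X)+H)\cdot\nabla\Psi\ge|\nabla\Psi|^2-O(1)\sqrt k\,|\nabla\Psi|
\ge\tfrac12|\nabla\Psi|^2-O(1)k .
\end{equation}

It remains to bound the Laplacian. With $\Tr_\cH$ the trace of operators on $\cH$, the
chain rule gives
\[
\Delta\Psi=\lambda\big[(\Delta U)(X)-(\Delta U)(\hX)\big]
+\Tr_\cH\big[(1-\mathsf J^2)\nabla^2S_0(\hX)\big]-\nabla S_0(\hX)\cdot\Delta\hX .
\]
An orthonormal basis $(E_\alpha)$ of Hermitian matrices satisfies
\begin{equation}\label{complete}
\sum_\alpha(E_\alpha)_{ab}(E_\alpha)_{cd}=\delta_{ad}\delta_{bc}.
\end{equation}
We treat the three terms in turn.
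\begin{itemize}
\item By \eqref{complete}, $\Delta U$ is a fixed linear combination of products of two
traces, of total degree at most $2p-2$. Substitute $X=\hX+D$. A trace with $j$ factors
$D$ is at most $O(1)\|D\|_j^j$, with the convention $\|D\|_0^0=mN$. Moreover
$\|D\|_j^j\|D\|_{j'}^{j'}\le mN\|D\|_{j+j'}^{j+j'}$. So the first term is at most
$O(1)N\lambda\sum_{j=1}^{2p-2}\|D\|_j^j$. For each of the at most $k$ non-zero singular
values $s$ of $D$ we use
$\lambda s^j\le\lambda+\lambda s^{2p-1}\le\epsilon\lambda^2s^{4p-2}+C_\epsilon$. The first
term is thus at most $O(1)N(\epsilon\Theta+C_\epsilon k)$.
\item The operator $1-\mathsf J^2$ has rank at most $2kN$ and norm at most $1$, and
$\nabla^2S_0(\hX)$ has norm $O(1)$. The second term is at most $O(1)kN$.
\item By \eqref{complete}, $\Delta\hX_i$ is diagonal in an eigenbasis of $X_i$, with
entries $2\sum_b\chi[x_a,x_b,x_a]$. These second divided differences are bounded, and
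vanish unless $x_a$ or $x_b$ is large. Hence $\|\Delta\hX\|_1\le O(1)kN$, and the third
term is at most $O(1)kN$.
\end{itemize}
Choosing $\epsilon$ small and using \eqref{L2} we find
$N^{-1}\Delta\Psi\le\frac14|\nabla\Psi|^2+O(1)\xi^2$. With \eqref{driftbound} this gives
\eqref{L3}.\qed

\section{Proof of Corollary \ref{topo}}

We use the following result of Parraud and Schnelli
\cite[Theorem 1.1, Corollary 1.3 and Section 3.2]{PS}, which builds on \cite{GMS,MS}.
If $U$ is self-adjoint and its trace is convex for all $N$, there is $c_U>0$ such that,
for each $\lambda\in[0,c_U]$, $F(\lambda U,N)$ has an asymptotic expansion to all orders
in $N^{-2}$. For small $\lambda$ the coefficient of $N^{-2g}$ is the convergent generating
series of maps of genus $g$. Uniform bounds allow us to propagate this expansion, by
means of Richardson extrapolation.

\begin{lemma}\label{propagate}
Let $\Omega\subset\C^n$ be open and connected, and let $f_N$ be locally uniformly bounded
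holomorphic functions on $\Omega$. Suppose that $f_N$ has an asymptotic expansion to all
orders in $N^{-2}$ at each point of a non-empty open subset $\Omega_0$ of
$\Omega\cap\R^n$. Then it has such an expansion locally uniformly on $\Omega$, with
holomorphic coefficients.
\end{lemma}

\begin{proof}
Fix a compact $\cK\subset\Omega$. We first show that there is $\omega>0$ with the following
property, for every $a>0$. If $h_N$ are locally uniformly bounded holomorphic functions
and $h_N=O(N^{-a})$ at each point of $\Omega_0$, then $\sup_\cK|h_N|=O(N^{-\omega a})$.

Take a closed polydisk in $\Omega$, with real center, whose real points lie in
$\Omega_0$, and normalize so that $|h_N|\le1$ on it. Let $Q$ be the concentric real cube
of half the size. Apply the Poisson inequality on the upper half disk to
$\log|h_N|\le0$, in each variable in turn. This gives $\log|h_N|\le c\int_Q\log|h_N|$ on a
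fixed small ball inside the product of the half disks. By Fatou's lemma,
$\limsup(\log N)^{-1}\int_Q\log|h_N|\le-a\operatorname{vol}Q$. The property therefore holds
on that ball. Hadamard's three circles theorem, applied along finitely many chains of
balls, extends it to $\cK$.

Given $s$, choose $d\ge s$ with $\omega(2d+2)\ge2s+2$. Define $a_{N,0},\dots,a_{N,d}$ by
\begin{equation}\label{rich}
\sum_{g=0}^da_{N,g}\,(jN)^{-2g}=f_{jN},\qquad j=1,\dots,d+1 .
\end{equation}
Inverting a Vandermonde matrix, $N^{-2g}a_{N,g}$ is a linear combination of the $f_{jN}$
with coefficients independent of $N$. So $h_N=N^{-2g}(a_{N+1,g}-a_{N,g})$ is locally
uniformly bounded, and it is $O(N^{-2d-2})$ at each point of $\Omega_0$. Hence
$a_{N+1,g}-a_{N,g}=O(N^{2g-2s-2})$ on $\cK$.

For $g\le s$ it follows that $a_{N,g}$ converges uniformly on $\cK$ to a limit $a_g$, with
error $O(N^{2g-2s-1})$. For $g>s$ it follows that $a_{N,g}=O(N^{2g-2s-1})$. Now
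\eqref{rich} with $j=1$ gives $f_N=\sum_{g\le s}a_gN^{-2g}+O(N^{-2s-1})$ on $\cK$. The $a_g$
do not depend on $s$, $d$ or $\cK$, by uniqueness of asymptotic expansions, and they are
holomorphic as locally uniform limits. Using $s+1$ in place of $s$ improves the
remainder to $O(N^{-2s-2})$.
\end{proof}

For $U\in\cC$, apply the lemma with $n=1$ to $\lambda\mapsto F(\lambda U,N)$, on the component
of $\{\lambda:\lambda U\in\cO\}$ which contains the positive axis, and with
$\Omega_0=(0,c_U)$. The required bounds are those of Theorem \ref{main}. We obtain the
continuation of the generating series, and an expansion at every point of $\cC$. Since
$\cC$ has non-empty interior among the self-adjoint polynomials, a second application,
with $\Omega=\cO$, proves \eqref{expansion}.\qed

\appendix

\section{Appendix: the real symmetric case}

Theorem \ref{main} and the bound \eqref{cumulants} remain true when $\cH$ is the space of
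tuples of real symmetric matrices. Convexity of $U$ is then needed only on that space.
The proof requires the following changes.
\begin{itemize}
\item Complex tuples are now complex symmetric, and gradients are symmetrized. The
transpose of a word in symmetric matrices is the reversed word, so gradients are still
non-commutative polynomials, with the same bounds on their coefficients. The dimension
of $\cH$ is at most $mN^2$, which is all that Lemma \ref{moment} uses.
\item Signed permutations are real, and the symmetrized matrix unit
$e_be_c^*+e_ce_b^*$ still has character $\epsilon_b\epsilon_c$. Section \ref{secnorm} is
otherwise unchanged.
\item The right hand side of \eqref{complete} becomes
$\frac12(\delta_{ad}\delta_{bc}+\delta_{ac}\delta_{bd})$. The new term adds single traces to
$\Delta U$. They are bounded by $O(1)\|D\|_j^j$, without any factor $N$. It also adds
$\chi[x_a,x_a,x_a]$ to the diagonal of $\Delta\hX$, and this vanishes unless $x_a$ is large.
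So Lemma \ref{large} still holds.
\item In Lemma \ref{coercive} one takes real eigenbases and real projections. Lemma
\ref{interior} holds by restriction.
\end{itemize}

\section{Appendix: Two convexity lemmas}

\begin{lemma}\label{coercive}
If $U$ is admissible, \eqref{coer} holds with $c$ independent of $N$.
\end{lemma}

\begin{proof}
The function $\Ut(X)=\lim_{t\to\infty}t^{-2p}U(tX)$ is convex and invariant under
conjugation. In any orthonormal basis, the diagonal part of $X$ is the average of its
conjugates by diagonal sign matrices. Hence for each $i$
\[
\Ut(X)\ge\sum_a\Ut\big((X_1)_{aa},\dots,(X_m)_{aa}\big)\ge c\sum_a|(X_i)_{aa}|^{2p}.
\]
Choosing an eigenbasis of $X_i$ and averaging over $i$ gives the first bound.

Let $s_1\ge s_2\ge\cdots$ be the singular values of $X$ and $t_1\ge t_2\ge\cdots$ those of
$\nabla\Ut(X)$, both completed by zeros. Fix $k\le mN$ and put
$\sigma_k=\sum_{j\le k}s_j^{2p}$. Each of $s_1,\dots,s_k$ comes from an eigenvector of some
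$X_i$. Let $P$ be the projection of $\C^N$ on the span of these $k$ vectors, and
$Q=1-P$. Averaging $X$ with its conjugate by $P-Q$ gives
$\Ut(X)\ge\Ut(PXP)+\Ut(QXQ)$. By convexity and by the first bound,
\[
\nabla\Ut(X)\cdot(X-QXQ)\ge\Ut(X)-\Ut(QXQ)\ge\Ut(PXP)\ge c\,\sigma_k .
\]
The tuple $X-QXQ=PX+QXP$ has rank at most $2mk$, and its norm $\|\cdot\|_{2p}$ is at most
$2(m\sigma_k)^{1/2p}$. Put $q=2p/(2p-1)$. By the inequalities of von Neumann and
H\"older, the left hand side is at most
$2(2m\sum_{j\le k}t_j^q)^{1/q}(m\sigma_k)^{1/2p}$. Therefore
\[
s_k^{2p}\le\frac{\sigma_k}k\le\frac{O(1)}k\sum_{j\le k}t_j^q .
\]
Raise this to the power $2/q=(2p-1)/p>1$ and sum over $k$. Hardy's inequality gives
$\sum_ks_k^{4p-2}\le O(1)\sum_jt_j^2$, which is the second bound.
\end{proof}

\begin{lemma}\label{interior}
There is a self-adjoint $U_*\in\cP$ such that $U_*+V$ is convex on $\cH$ for all $N$ and all
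self-adjoint $V\in\cP$ with $\|V\|_\cP\le1$. Consequently, for $U\in\cC$, the point $U+U_*$ is
interior to $\cC$.
\end{lemma}

\begin{proof}
Consider the Hilbert space with orthonormal basis the words of length at most $p$. Let
$l_i$ add the letter $i$ on the left, and annihilate the words of length $p$. Put
$a_i=l_i+l_i^*$. For a word $w$ of length $|w|\le p$, the matrix $w[a]$ obtained by
substitution sends the empty word to $w$ plus shorter words. These matrices are
therefore linearly independent.

Put $L=\sum_ia_i\otimes X_i$ and, for $H\in\cH$, $M=\sum_ia_i\otimes H_i$. Let $1\le k\le p$. In
an eigenbasis of $L$, with eigenvalues $x_a$, the second derivative of $\Tr L^{2k}$ in the
direction $H$ is
\[
2k\sum_{a,b}\frac{x_a^{2k-1}-x_b^{2k-1}}{x_a-x_b}|M_{ab}|^2
\ge k\sum_{a,b}\big(x_a^{2k-2}+x_b^{2k-2}\big)|M_{ab}|^2\ge\big|L^jML^{k-1-j}\big|^2
\]
for each $0\le j\le k-1$. The first inequality is equivalent to
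$(x_a^2-x_b^2)(x_a^{2k-2}-x_b^{2k-2})\ge0$. Now
\[
L^jML^{k-1-j}=\sum_{|w|=j}\ \sum_i\ \sum_{|w'|=k-1-j}w[a]\,a_i\,w'[a]\otimes w[X]\,H_i\,w'[X].
\]
By linear independence, the second derivative of $\sum_{k=1}^p\Tr L^{2k}$ is at least
$c\,\Sigma$, where
\[
\Sigma:=\sum_i\ \sum_{|w|+|w'|\le p-1}\big|w[X]\,H_i\,w'[X]\big|^2 .
\]
On the other hand, the second derivative of the trace of a word of length at most $2p$
is a sum of at most $4p^2$ terms $\Tr(w[X]H_iw'[X]H_j)$ with $|w|+|w'|\le2p-2$. Such a
cyclic word can be cut in two pieces, each with one factor $H$ and at most $p-1$ factors
$X$. By the Cauchy--Schwarz inequality each term is at most $\Sigma$ in modulus. So
$U_*=4p^2c^{-1}\sum_k\Tr L^{2k}$ has the required property.

Finally the part of degree $2p$ of $U_*+V$ is convex, even and zero at the origin, hence
non-negative. Thus $U+U_*+V$ is admissible whenever $U$ is.
\end{proof}

\end{document}
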